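\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\avg}{avg}
\allowdisplaybreaks

\title{Computing $1/6$-Approximate Nash Equilibria\\ in Symmetric Bimatrix Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm that computes a symmetric
$1/6$-approximate Nash equilibrium of every symmetric bimatrix game. The best
guarantee in the literature was $1-1/\sqrt2+\delta\approx0.293$, due to
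Soleymani, Jaillet and Farina. On an $n\times n$ game, our basic algorithm
achieves $1/6+\delta$ in time $n^2\poly(\log n,1/\delta)$, or in time
$n\poly(\log n,1/\delta)$ with randomization. A refinement goes strictly below
$1/6$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Every finite game has a Nash equilibrium~\cite{Nash}, but computing one is
$\mathsf{PPAD}$-complete already for two players~\cite{DGP,CDT}. One therefore
asks for an $\eps$-approximate equilibrium, in which payoffs lie in $[0,1]$ and
no deviation gains more than $\eps$. Quasi-polynomial time suffices for every
constant $\eps>0$~\cite{LMM}. For some constant it is also necessary, assuming
the exponential-time hypothesis for $\mathsf{PPAD}$~\cite{Rub}. The smallest
error achievable in polynomial time is unknown.

We study this question for \emph{symmetric} games $\mathcal G=(A,A^\top)$ with
$A\in[0,1]^{n\times n}$, and we require both players to use the same mixed
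strategy $p$. The profile $(p,p)$ is an $\eps$-approximate Nash equilibrium
exactly when
\[
 \Reg(p)\coloneqq\max_{i\in[n]}e_i^\top Ap-p^\top Ap\le\eps .
\]

\paragraph{The current frontier.}
Kontogiannis and Spirakis~\cite{KS} obtained the guarantee $1/3+\delta$ in 2011.
It stood until Soleymani, Jaillet and Farina~\cite{SJF} reached
$1-1/\sqrt2+\delta$. Their algorithm extracts an initial strategy from one
zero-sum game and repairs it using a sequence of further zero-sum games, with
weights chosen so that the regret bounds telescope.

\paragraph{Our contribution.}
We lower the guarantee from $0.2928\ldots$ to less than $1/6$. From~\cite{SJF}
we keep the plan of amortizing over a sequence of zero-sum games. Our games,
however, need only produce a \emph{partial} strategy, which may lack up to half
of its probability mass. A chain of coupled no-regret learners supplies the
rest. The amount of missing mass is a free parameter of each game, and a
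suitable schedule makes all cross terms in the amortization cancel.

\subsection{Our Results}

Our main theorem gives a family of algorithms. The algorithm with parameter $K$
solves $K+1$ auxiliary zero-sum games.

\begin{theorem}[Main result]\label{thm:main}
For every integer $K\ge1$ and every $\delta\in(0,1)$, there is a deterministic
algorithm that, given $A\in[0,1]^{n\times n}$, computes a symmetric
$(\eps_K+\delta)$-approximate Nash equilibrium of $(A,A^\top)$, where
\begin{equation}\label{eq:epsK}
 \eps_K\coloneqq\frac{J_K}{1+J_K},\qquad
 J_K\coloneqq\frac15+\frac{9K^2+5K-2}{60K(K+1)^2}.
\end{equation}
It runs in time $n^2\poly(\log n,K,1/\delta)$. A randomized version runs in time
$n\poly(\log n,K,1/\delta)$ and succeeds with probability at least $1-1/n$.
\end{theorem}

\begin{corollary}\label{cor:sixth}
A symmetric $(1/6+\delta)$-approximate Nash equilibrium of a symmetric bimatrix
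game can be computed in deterministic time $n^2\poly(\log n,1/\delta)$ and in
randomized time $n\poly(\log n,1/\delta)$.
\end{corollary}

The randomized time is optimal in $n$ up to logarithmic factors. If $A$ is zero
except for one row of ones, then any strategy of regret below $1/2$ identifies
that row, and finding it takes $\Omega(n)$ payoff queries.

It is natural to ask whether $1/6$ is the best constant achievable in polynomial
time. It is not, although the margin we prove is small.

\begin{theorem}\label{thm:below}
A symmetric $0.16665$-approximate Nash equilibrium of a symmetric bimatrix game
can be computed in deterministic time $n^2\poly(\log n)$ and in randomized time
$n\poly(\log n)$. In particular, the guarantee $1/6$ holds with no additive
slack.
\end{theorem}

There is also a consequence for games without symmetry.

\begin{corollary}\label{cor:sum}
In every bimatrix game with payoffs in $[0,1]$, one can compute in polynomial
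time a profile in which the regrets of the two players sum to less than $1/3$.
\end{corollary}

\subsection{Technical Overview and Proof Strategy}

Write $u(x)\coloneqq x^\top Ax$ and $S(x,y)\coloneqq x^\top Ay+y^\top Ax$.

\paragraph{Completing a partial strategy.}
Let $r\ge0$ have total mass $1-\gamma$. Suppose that we could find a strategy
$w$ that is a best response to $r+\gamma w$. Then
\begin{equation}\label{eq:ideal}
 \Reg(r+\gamma w)
 =\bigl[w^\top Ar-\gamma S(r,w)-u(r)\bigr]+\gamma(1-\gamma)\,u(w).
\end{equation}
The bracket is affine in $w$, and we call its maximum $\psi(r)$. We may also
assume $u(w)\le1-\eps$, since otherwise $w$ itself has regret at most $\eps$.
The regret is then at most $\psi(r)+\gamma(1-\gamma)(1-\eps)$.

Finding such a $w$ is an equilibrium problem. We show that when $\gamma\le1/2$,
the same regret bound can be achieved without solving it. The missing mass is
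divided among no-regret learners with weights $c_1,c_2,\ldots$, and each learner
is compared with the average play of its predecessor. The Catalan recurrence
$c_m=\sum_a c_ac_{m-a}$ makes these comparisons telescope. Starting from
$c_1=\gamma(1-\gamma)$, the weights sum to $\min\{\gamma,1-\gamma\}$, which
explains the restriction on $\gamma$.

\paragraph{From one game to many.}
For $\gamma=1/2$, one zero-sum game gives $\psi(r)\le0$, at the price
$\gamma(1-\gamma)=1/4$. To lower the price, we try to minimize $\psi$ for a
sequence of values of $\gamma$ rising from near $0$ to $1/2$. Each attempt is a
zero-sum game, and its maximizing strategy is mixed into all later partial
strategies. In the analysis, we test each maximizing strategy against the
average of those computed after it. The resulting payoffs sum to at most zero
under a schedule whose limit is $\gamma=(1-x^2)/2$, with $x$ uniform in $[0,1]$.
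The average price is
\[
 \int_0^1\frac{1-x^4}{4}\,dx=\frac15,
\]
and $\eps=(1-\eps)/5$ gives $\eps=1/6$. These games discard one nonnegative
payoff term. Recovering part of it yields Theorem~\ref{thm:below}.

\section{Related Work}

For general bimatrix games, the polynomial-time guarantee went from
$1/2$~\cite{DMP1} to $0.382$~\cite{DMP2}, $0.364$~\cite{BBM},
$0.3393+\delta$~\cite{TS} and $1/3+\delta$~\cite{DFM}. Li and Li~\cite{LL}
recently obtained approximately $0.30954$, and a further improvement to
approximately $0.30919$ by Gondauri is reported in~\cite{TDF}. These algorithms
need not return a symmetric profile on a symmetric game. Gondauri~\cite{Gon}
obtains $1/5$ for a special class of symmetric games, the common-kernel games.
For symmetric equilibria of arbitrary symmetric games, the closest results are
\cite{KS} and~\cite{SJF}.

Several of our ingredients have precedents. The warm-up in
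Section~\ref{sec:warmup} starts from the zero-sum game given by the difference
of the payoff matrices, as do Bosse, Byrka and Markakis~\cite{BBM}. The
observation that a strategy with large self-payoff is an approximate equilibrium
is used in~\cite{SJF}, and the certificate in Section~\ref{sec:padding} extends
their saddle-gap certificate. Solving a zero-sum game by playing multiplicative
weights against best responses is due to Freund and Schapire~\cite{FS}. Mixing
the plays of many no-regret learners is familiar from swap-regret
algorithms~\cite{DDFG,PR}, where the learners are coupled differently.

Sampling gives sublinear-time algorithms for zero-sum games~\cite{GK}. Fearnley
and Savani~\cite{FeS} used it to find $0.382$-approximate equilibria of general
bimatrix games with $O(n\log n)$ payoff queries. Our randomized implementation
uses sampling in the same standard way.

\section{Preliminaries}

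We assume $n\ge2$ and write $\Delta_n$ for the set of mixed strategies. The
\emph{mass} of a vector $x\ge0$ is $|x|\coloneqq\sum_ix_i$. The only property of
$A$ that we use is
\[
 0\le x^\top Ay\le|x|\,|y|\qquad\text{for all }x,y\ge0 .
\]
In running times, we assume direct access to the leading bits of each entry of
$A$. For rational input, extracting these bits takes polynomial time.

We use the standard guarantee for multiplicative weights. The following form is
\cite[Theorem~2.1]{AHK} with costs $g^\ell/2$ and rate $\theta/4$.

\begin{lemma}\label{lem:mw}
Let $\theta\in(0,1]$ and $T\coloneqq\lceil16\theta^{-2}\ln n\rceil$. Given
$g^1,\ldots,g^T\in[-2,2]^n$, define $x^\ell\in\Delta_n$ by
$x^\ell_i\propto\prod_{k<\ell}(1-\theta g^k_i/8)$. Then
\[
 \frac1T\sum_{\ell=1}^T\langle g^\ell,x^\ell-x\rangle\le\theta
 \qquad\forall x\in\Delta_n .
\]
\end{lemma}

We call this rule a \emph{$\theta$-learner}, and write $\avg_\ell$ for the
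average over its $T$ rounds. The guarantee holds for every sequence of losses.
Thus $g^\ell$ may depend on $x^\ell$, and the comparison point $x$ may depend on
the whole run.

\begin{lemma}[\cite{FS}]\label{lem:zerosum}
Let $\Psi\colon\Delta_n\times\Delta_n\to[-1,1]$ be affine in each argument. Let
a $\theta$-learner play $z^\ell$ and receive the loss $\Psi(w^\ell,\cdot)$,
where $w^\ell$ maximizes $\Psi(\cdot,z^\ell)$. Then the averages $\bar w,\bar z$
satisfy $\max_w\Psi(w,\bar z)\le\min_z\Psi(\bar w,z)+\theta$.
\end{lemma}

\begin{proof}
For all $w$ and $z$, we have
$\Psi(w,\bar z)\le\avg_\ell\Psi(w^\ell,z^\ell)\le\Psi(\bar w,z)+\theta$.
\end{proof}

\section{The Completion Procedure}\label{sec:completion}

A \emph{partial strategy} is a vector $r\ge0$ whose \emph{missing mass}
$\gamma\coloneqq1-|r|$ lies in $[0,1/2]$. For a target error $\eps\in[0,1]$,
define
\begin{align}
 \psi(r)&\coloneqq\max_{w\in\Delta_n}\bigl[w^\top Ar-\gamma S(r,w)\bigr]-u(r),
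 \label{eq:psi}\\
 E_\eps(r)&\coloneqq\psi(r)+\gamma(1-\gamma)(1-\eps)-\eps .\label{eq:excess}
\end{align}
We call $E_\eps(r)$ the \emph{excess} of $r$. This section turns a partial
strategy of nonpositive excess into a strategy of regret at most $\eps+\delta$.

Fix $r$ and an integer $N\ge1$. Define
\[
 c_1\coloneqq\gamma(1-\gamma),\qquad
 c_m\coloneqq\sum_{a=1}^{m-1}c_ac_{m-a}\quad(m\ge2),\qquad
 \sigma_k\coloneqq\sum_{m=k}^Nc_m,\qquad
 \tau\coloneqq\gamma-\sigma_1 .
\]

\begin{lemma}\label{lem:catalan}
We have $0\le\tau\le1/(2\sqrt N)$.
\end{lemma}

\begin{proof}
The recurrence gives $c_m=\mathrm{Cat}_{m-1}\,c_1^m$, where
$\mathrm{Cat}_j=\binom{2j}{j}/(j+1)$. Since $c_1\le1/4$ and $\gamma\le1/2$, the
Catalan generating function gives
\[
 \sum_{m\ge1}c_m=\frac{1-\sqrt{1-4c_1}}2=\frac{1-(1-2\gamma)}2=\gamma .
\]
Hence $\tau=\sum_{m>N}c_m\ge0$. The numbers $b_m\coloneqq4^{-m}\binom{2m}{m}$
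satisfy $b_{m-1}-b_m=2\,\mathrm{Cat}_{m-1}4^{-m}\ge2c_m$. Therefore
$\tau\le b_N/2\le1/(2\sqrt N)$.
\end{proof}

We now define the losses of the learners. Let
\[
 I\coloneqq\{(a,b):a\ge0,\ b\ge1,\ a+b<N\},\qquad
 \phi_{a,b}\coloneqq\sum_{i=a+1}^{a+b}c_i\,c_{a+b+1-i}.
\]
For tuples of strategies $h=(h_0,\ldots,h_N)$ and $x=(x_1,\ldots,x_N)$, put
\begin{equation}\label{eq:Lambda}
 \Lambda(h;x)\coloneqq c_1h_0^\top Ax_1
 +\sum_{(a,b)\in I}\phi_{a,b}\bigl(h_a^\top Ax_{b+1}-x_{a+1}^\top Ah_b\bigr)
 +\sum_{k=1}^N\sigma_k\,S(r,h_{k-1}-x_k).
\end{equation}
For fixed $x$, this is an affine function of $h$. For fixed $h$, it equals a
constant plus $\sum_k\langle g_k(h),x_k\rangle$, where
\begin{equation}\label{eq:g}
 g_k(h)\coloneqq\mathbf 1_{\{k=1\}}\,c_1A^\top h_0
 +\!\!\sum_{a:(a,k-1)\in I}\!\!\phi_{a,k-1}A^\top h_a
 -\!\!\sum_{b:(k-1,b)\in I}\!\!\phi_{k-1,b}Ah_b
 -\sigma_k(A+A^\top)r .
\end{equation}
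Since $0\le\phi_{a,b}\le c_{a+b+1}$, every entry of $g_k(h)$ lies in
$[-3\sigma_k,\sigma_k]\subseteq[-3/2,1/2]$.

The function $\Lambda$ is designed for two evaluations. At
$x=(h_1,\ldots,h_N)$ it controls the regret, and at the shifted tuple almost all
of it vanishes.

\begin{lemma}\label{lem:shift}
Let $h_0,\ldots,h_N\in\Delta_n$ and $q\coloneqq r+\sum_{k=1}^Nc_kh_k$. Then
\begin{align}
 \Lambda(h;h_0,\ldots,h_{N-1})&=c_1u(h_0),\label{eq:shifted}\\
 h_0^\top Aq-u(q)&\le h_0^\top Ar-\sigma_1S(r,h_0)-u(r)
   +\Lambda(h;h_1,\ldots,h_N).\label{eq:unshifted}
\end{align}
\end{lemma}

\begin{proof}
If $x_k=h_{k-1}$ for all $k$, then every summand of both sums in
\eqref{eq:Lambda} is zero. This proves \eqref{eq:shifted}.

Now take $x_k=h_k$. Fix $m\in\{2,\ldots,N\}$ and write
$X_a\coloneqq h_a^\top Ah_{m-a}$. The pairs $(a,b)\in I$ with $a+b+1=m$
contribute
\[
 \sum_{a=0}^{m-2}\ \sum_{i=a+1}^{m-1}c_ic_{m-i}(X_a-X_{a+1})
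 =\sum_{i=1}^{m-1}c_ic_{m-i}(X_0-X_i)
 =c_mh_0^\top Ah_m-\sum_{i=1}^{m-1}c_ic_{m-i}\,h_i^\top Ah_{m-i}.
\]
Summation by parts turns the last sum in \eqref{eq:Lambda} into
$\sigma_1S(r,h_0)-\sum_kc_kS(r,h_k)$. With $v\coloneqq q-r=\sum_kc_kh_k$, we
obtain
\[
 \Lambda(h;h_1,\ldots,h_N)
 =h_0^\top Av-\sum_{\substack{a,b\ge1\\a+b\le N}}c_ac_b\,h_a^\top Ah_b
  +\sigma_1S(r,h_0)-S(r,v).
\]
The double sum is at most $u(v)$, because $A\ge0$. Comparing with
\[
 h_0^\top Aq-u(q)=h_0^\top Ar+h_0^\top Av-u(r)-S(r,v)-u(v)
\]
gives \eqref{eq:unshifted}.
\end{proof}

\begin{algorithm}[ht]
\caption{$\textsc{Complete}(r,\delta)$}\label{alg:complete}
\begin{algorithmic}[1]
\Require A partial strategy $r$ and $\delta\in(0,1)$
\State Set $N\coloneqq\lceil9/\delta^2\rceil$ and $\theta\coloneqq\delta/(2N)$,
       and start $N$ separate $\theta$-learners.
\For{each round $\ell=1,\ldots,T$}
 \State Let $h_1^\ell,\ldots,h_N^\ell$ be the plays of the learners, and set
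        $q^\ell\coloneqq r+\sum_{k=1}^Nc_kh_k^\ell$.
 \State Let $h_0^\ell$ be a pure strategy $e_i$ maximizing $e_i^\top Aq^\ell$.
 \State Set $p^\ell\coloneqq q^\ell+\tau h_0^\ell\in\Delta_n$.
 \State For each $k\in[N]$, give learner $k$ the loss vector $g_k(h^\ell)$.
\EndFor
\State \Return a strategy of least regret among $p^1,\ldots,p^T$ and
       $\bar h_0\coloneqq\avg_\ell h_0^\ell$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:complete}
For every $\eps\in[0,1]$, the output of $\textsc{Complete}(r,\delta)$ has regret
at most $\eps+\max\{E_\eps(r),0\}+\delta$.
\end{lemma}

\begin{proof}
Let $\bar h\coloneqq\avg_\ell h^\ell$. Apply Lemma~\ref{lem:mw} to learner $k$
with comparison point $\bar h_{k-1}$, and sum over $k$. Since $\Lambda$ is
affine in $h$, this gives
\[
 \avg_\ell\Lambda(h^\ell;h_1^\ell,\ldots,h_N^\ell)
 \le\Lambda(\bar h;\bar h_0,\ldots,\bar h_{N-1})+N\theta
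 =c_1u(\bar h_0)+\delta/2,
\]
where the equality is \eqref{eq:shifted}.

Adding mass $\tau$ to $q^\ell$ raises the best-response payoff by at most $\tau$
and cannot lower $u$. Hence
$\Reg(p^\ell)\le(h_0^\ell)^\top Aq^\ell-u(q^\ell)+\tau$. Averaging
\eqref{eq:unshifted} over the rounds now yields
\begin{align*}
 \avg_\ell\Reg(p^\ell)
 &\le\bar h_0^\top Ar-(\gamma-\tau)S(r,\bar h_0)-u(r)+c_1u(\bar h_0)+\delta/2+\tau\\
 &\le\psi(r)+\gamma(1-\gamma)\,u(\bar h_0)+\delta .
\end{align*}
The second step uses $S(r,\bar h_0)\le2$ and $3\tau\le\delta/2$, the latter by
Lemma~\ref{lem:catalan}.

If $u(\bar h_0)\le1-\eps$, then some $p^\ell$ has regret at most
$\eps+E_\eps(r)+\delta$. Otherwise
$\Reg(\bar h_0)\le1-u(\bar h_0)<\eps$.
\end{proof}

\section{Warm-up: The Single-Game Algorithm}\label{sec:warmup}

It remains to find a partial strategy of small excess. The matrix $A-A^\top$ is
skew-symmetric, so the zero-sum game it defines has value $0$. Linear
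programming therefore gives $x\in\Delta_n$ with $(A-A^\top)x\le0$. For
$r\coloneqq x/2$ we have $\gamma=1/2$ and
\[
 \psi(r)=\tfrac14\max_{w\in\Delta_n}w^\top(A-A^\top)x-\tfrac14u(x)\le0 .
\]
Thus $E_\eps(r)\le(1-\eps)/4-\eps$, which vanishes at $\eps=1/5$.

Here the coefficient $\gamma(1-\gamma)$ takes its largest possible value. For
smaller $\gamma$, the terms $w^\top Ar$ and $r^\top Aw$ in \eqref{eq:psi} have
unequal weights, and skew-symmetry no longer bounds $\psi$. The next section
restores the cancellation on average over a sequence of games.

\section{The Algorithm with Amortized Games}\label{sec:algorithm}

Fix $K\ge1$ and put $L\coloneqq K(K+1)$. We solve games in the order
$t=K,K-1,\ldots,0$, so that $t$ counts the games still to come. The schedule is
\begin{equation}\label{eq:schedule}
 d_t\coloneqq\frac tL,\qquad
 \beta_t\coloneqq t\,d_t,\qquad
 \gamma_t\coloneqq\sum_{s=t}^Kd_s=\frac12\Bigl(1-\frac{t(t-1)}L\Bigr)\in[0,1/2].
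\end{equation}
Since $\beta_t-d_t=t(t-1)/L=1-2\gamma_t$, it satisfies
\begin{equation}\label{eq:mass}
 \sum_{s>t}d_s+\beta_t+\gamma_t=1 .
\end{equation}

Game $t$ produces a strategy $w_t$. Given the earlier strategies
$w_K,\ldots,w_{t+1}$, define
\[
 y_t\coloneqq\sum_{s>t}d_sw_s,\qquad
 r_t(z)\coloneqq y_t+\beta_tz\quad(z\in\Delta_n).
\]
By \eqref{eq:mass}, $r_t(z)$ is a partial strategy with missing mass $\gamma_t$.
In the zero-sum game $\mathcal Z_t$, the maximizer chooses $w\in\Delta_n$, the
minimizer chooses $z\in\Delta_n$, and the payoff is
\begin{equation}\label{eq:game}
\begin{aligned}
 \Psi_t(w,z)&\coloneqq w^\top Ar_t(z)-Q_t(w,z),\\
 Q_t(w,z)&\coloneqq\gamma_tS(r_t(z),w)+u(y_t)+\beta_tS(y_t,z).
\end{aligned}
\end{equation}
This payoff is affine in each argument. It lies in $[-1,1]$, because
\begin{equation}\label{eq:Qbound}
 0\le Q_t(w,z)\le2\gamma_t(1-\gamma_t)+(1-\gamma_t)^2-\beta_t^2
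 =1-\gamma_t^2-\beta_t^2 .
\end{equation}
Expanding $u(r_t(z))$ shows that
\begin{equation}\label{eq:psigame}
 \psi(r_t(z))=\max_w\Psi_t(w,z)-\beta_t^2u(z)\le\max_w\Psi_t(w,z).
\end{equation}

\begin{algorithm}[ht]
\caption{Completion with Amortized Games}\label{alg:main}
\begin{algorithmic}[1]
\Require $A\in[0,1]^{n\times n}$, an integer $K\ge1$, and $\delta\in(0,1)$
\For{$t=K,K-1,\ldots,0$}
 \State Use Lemma~\ref{lem:zerosum} to find $w_t,z_t$ with
        $\max_w\Psi_t(w,z_t)\le\min_z\Psi_t(w_t,z)+\delta/4$.
 \State Set $p_t\coloneqq\textsc{Complete}(r_t(z_t),\delta/4)$.
\EndFor
\State \Return $(p,p)$, where $p$ has least regret among $p_0,\ldots,p_K$.
\end{algorithmic}
\end{algorithm}

\section{Analysis of the Amortized Algorithm}\label{sec:analysis}

We first bound the regret of Algorithm~\ref{alg:main} in exact arithmetic. We
then describe the refinement that goes below $1/6$, account for precision and
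running time, and prove the results of the introduction.

\subsection{Amortized Regret Analysis}

The strategy $w_t$ secures its payoff in $\mathcal Z_t$ against every $z$,
including strategies that the algorithm has not yet computed. We test it against
\[
 \hat z_t\coloneqq\frac1t\sum_{j<t}w_j\quad(t\ge1),
 \qquad\text{so that}\qquad
 \beta_t\hat z_t=d_t\sum_{j<t}w_j .
\]
Since $\beta_0=0$, the strategy $\hat z_0$ can be arbitrary.

\begin{lemma}\label{lem:cancel}
For all $w_0,\ldots,w_K\in\Delta_n$,
\[
 \sum_{t=0}^K\Psi_t(w_t,\hat z_t)=-\sum_{s=1}^Ks\,d_s^2\,u(w_s)\le0 .
\]
\end{lemma}

\begin{proof}
We have $r_t(\hat z_t)=\sum_{s\ne t}d_{\max\{s,t\}}w_s$, so the left-hand side
is a linear combination of the numbers $w_s^\top Aw_j$. The diagonal term
$u(w_s)$ arises only from $-u(y_t)$ with $t<s$. Its coefficient is therefore
$-s\,d_s^2$.

Fix $j<s$ and consider either one of $w_s^\top Aw_j$ and $w_j^\top Aw_s$. Its
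coefficient receives the following contributions.
\begin{itemize}
\item Games $t>s$ contribute nothing. Both $w_s$ and $w_j$ occur only in
      $\hat z_t$, and $\Psi_t$ has no term quadratic in $z$.
\item Games $s$ and $j$ together contribute $d_s(1-\gamma_s-\gamma_j)$. Exactly
      one of them contributes $d_s$ through $w_t^\top Ar_t(\hat z_t)$, and each
      contributes $-\gamma_td_s$ through $-\gamma_tS(r_t(\hat z_t),w_t)$.
\item Each game $t$ with $j<t<s$ contributes $-d_sd_t$, through
      $-\beta_tS(y_t,\hat z_t)$.
\item Each of the $j$ games $t<j$ contributes $-d_sd_j$, through $-u(y_t)$.
\end{itemize}
Since $\gamma_s=\sum_{t\ge s}d_t$ and $jd_j=\beta_j$, the total is
\[
 d_s\Bigl(1-\gamma_j-\gamma_s-\sum_{j<t<s}d_t-jd_j\Bigr)
 =d_s\Bigl(1-\gamma_j-\sum_{t>j}d_t-\beta_j\Bigr),
\]
which is zero by \eqref{eq:mass}.
\end{proof}

\begin{lemma}\label{lem:price}
The schedule satisfies $\frac1{K+1}\sum_{t=0}^K\gamma_t(1-\gamma_t)=J_K$.
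\end{lemma}

\begin{proof}
By \eqref{eq:schedule},
$\gamma_t(1-\gamma_t)=\frac14\bigl(1-t^2(t-1)^2/L^2\bigr)$. The power-sum
formulas give $\sum_{t=0}^Kt^2(t-1)^2=L(K-1)(3K^2-2)/15$. The average is
therefore
\[
 \frac14-\frac{(K-1)(3K^2-2)}{60K(K+1)^2}
 =\frac15+\frac{9K^2+5K-2}{60K(K+1)^2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:exact}
In exact arithmetic, Algorithm~\ref{alg:main} returns a profile of regret at
most $\eps_K+\delta/2$.
\end{lemma}

\begin{proof}
Let $\eps\coloneqq\eps_K$, so that $(1-\eps)J_K=\eps$. By \eqref{eq:psigame} and
the choice of $w_t$ and $z_t$,
\[
 E_\eps(r_t(z_t))\le\Psi_t(w_t,\hat z_t)+\delta/4
   +\gamma_t(1-\gamma_t)(1-\eps)-\eps .
\]
By Lemmas~\ref{lem:cancel} and~\ref{lem:price}, the average of the right-hand
side over $t$ is at most $\delta/4$. Hence some $r_t(z_t)$ has excess at most
$\delta/4$, and Lemma~\ref{lem:complete} gives $\Reg(p_t)\le\eps+\delta/2$.
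\end{proof}

\subsection{Going Below One-Sixth}\label{sec:padding}

Inequality \eqref{eq:psigame} discards $\beta_t^2u(z)$. If the learner in game
$t$ takes this term into account, its guarantee improves by a multiple of
$\hat z_t^\top Az_t$. We spend this gain by adding a small multiple of $z_t$ to
later partial strategies.

\begin{lemma}\label{lem:padding}
Let $\eps\coloneqq0.16664$. There are absolute constants $K$ and $\theta$ such
that $K+1$ runs of a $\theta$-learner produce a list of $O(\log n)$ partial
strategies, one of which has excess $E_\eps<-9\cdot10^{-6}$.
\end{lemma}

\begin{proof}
We keep the schedule \eqref{eq:schedule} and the definitions of $y_t$, $r_t$,
$\Psi_t$ and $\hat z_t$. For $t=K,\ldots,0$, put
\[
 F_t\coloneqq
 \begin{cases}\sum_{s>t}\kappa_s\beta_sd_s\,z_s&\text{if }t\ge0.96K,\\
 0&\text{otherwise,}\end{cases}
 \qquad
 \kappa_t\coloneqq\frac1{1+|F_t|},\qquad
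 r_t'(z)\coloneqq\kappa_t\bigl(r_t(z)+F_t\bigr).
\]
Then $r_t'(z)$ is a partial strategy with missing mass $\kappa_t\gamma_t$.

At step $t$, run a $\theta$-learner. When it plays $z^\ell$, add $r_t'(z^\ell)$
to the list, choose $w^\ell$ to maximize $\Psi_t(w,z^\ell)+w^\top AF_t$, and
give the learner the affine loss
\[
 z\longmapsto\Psi_t(w^\ell,z)-\kappa_t\beta_t^2\,z^\top Az^\ell .
\]
By \eqref{eq:Qbound}, this loss takes values in $[-1,1]$. Let $w_t$ and $z_t$ be
the averages of the $w^\ell$ and the $z^\ell$.

\emph{The excess of one entry.} Dropping nonnegative terms that involve $F_t$
from $S$ and $u$ in \eqref{eq:psi} gives
\[
 \frac{\psi(r_t'(z))}{\kappa_t}
 \le\max_w\bigl[w^\top A(r_t(z)+F_t)-\kappa_tQ_t(w,z)\bigr]-\kappa_t\beta_t^2u(z).
\]
By \eqref{eq:Qbound}, replacing $\kappa_tQ_t$ by $Q_t$ costs at most
$(1-\kappa_t)(1-\gamma_t^2-\beta_t^2)$. The remaining terms of
$E_\eps(r_t'(z))/\kappa_t$ are
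\[
 \gamma_t(1-\kappa_t\gamma_t)(1-\eps)-\frac\eps{\kappa_t}
 \le\gamma_t(1-\gamma_t)(1-\eps)+(1-\kappa_t)\gamma_t^2-\eps-\eps|F_t| .
\]
Since $1-\kappa_t\le|F_t|$, we conclude that
\begin{equation}\label{eq:padded}
 \frac{E_\eps(r_t'(z))}{\kappa_t}
 \le H_t(z)+\gamma_t(1-\gamma_t)(1-\eps)-\eps-|F_t|\,(\eps-1+\beta_t^2),
\end{equation}
where
$H_t(z)\coloneqq\max_w[\Psi_t(w,z)+w^\top AF_t]-\kappa_t\beta_t^2u(z)$.

\emph{Averaging over the list.} Lemma~\ref{lem:mw} with comparison point
$\hat z_t$ gives
\[
 \avg_\ell H_t(z^\ell)
 \le\Psi_t(w_t,\hat z_t)+w_t^\top AF_t-\kappa_t\beta_t^2\,\hat z_t^\top Az_t+\theta .
\]
Sum over $t$. The terms $\Psi_t(w_t,\hat z_t)$ have nonpositive sum by
Lemma~\ref{lem:cancel}. So do the next two terms together, because
\[
 \sum_t\kappa_t\beta_t^2\,\hat z_t^\top Az_t
 =\sum_jw_j^\top A\sum_{t>j}\kappa_t\beta_td_t\,z_t
 \ge\sum_jw_j^\top AF_j .
\]
By \eqref{eq:padded} and Lemma~\ref{lem:price}, the average of
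$E_\eps/\kappa_t$ over the list is therefore at most
\begin{equation}\label{eq:listavg}
 (1-\eps)J_K-\eps+\theta-G_K,\qquad
 G_K\coloneqq\frac1{K+1}\sum_{t\ge0.96K}|F_t|\,(\eps-1+\beta_t^2).
\end{equation}
This quantity does not depend on $A$.

\emph{The constants.} Since $\beta_sd_s=s^3/L^2\le1/K$, we have $|F_t|\le0.04$
and $\kappa_t\ge1/1.04$ for all $t$. Write $x=t/K$. As $K\to\infty$, uniformly
in $t$,
\[
 \beta_t^2=x^4+o(1),\qquad \sum_{s>t}\beta_sd_s=\frac{1-x^4}4+o(1).
\]
Because $0.15<1-0.96^4<\eps$, all summands of $G_K$ are nonnegative for large
$K$. Substituting $v=1-x^4$ and using $|dv/dx|\le4$, we get
\[
 \liminf_{K\to\infty}G_K
 \ge\frac1{4.16}\int_{0.96}^1(1-x^4)(\eps-1+x^4)\,dx
 \ge\frac1{16.64}\int_0^{0.15}v(\eps-v)\,dv
 =\frac{0.0007497}{16.64}>4.5\cdot10^{-5}.
\]
On the other hand, $(1-\eps)J_K-\eps\to(1-\eps)/5-\eps=3.2\cdot10^{-5}$. With
$\theta\coloneqq10^{-6}$ and a large enough constant $K$, the bound
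\eqref{eq:listavg} is below $-10^{-5}$. Some entry of the list then has
$E_\eps<-10^{-5}/1.04$.
\end{proof}

\subsection{Precision and Running Time}\label{sec:time}

We may assume that $1/\delta$ is an integer. Algorithm~\ref{alg:main} accesses
$A$ only through $P=\poly(\log n,K,1/\delta)$ products $Ax$ and $A^\top x$ with
$x\ge0$ and $|x|\le1$. Apart from these, it performs
$n\poly(\log n,K,1/\delta)$ arithmetic operations.

Suppose that each product is known only up to an error $\eta$ in each
coordinate. Every loss vector, every objective that is maximized, and every
regret that is compared is formed from such products and their inner products
with vectors of mass at most one. The absolute values of the coefficients sum to
$O(1)$, so each of these quantities is known up to $O(\eta)$. We round the
estimated losses to multiples of $\eta$. For small $\eta$ they remain in
$[-2,2]$.

Each learner then has regret at most $\theta+O(\eta)$ for the true losses, and
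each maximization or comparison is correct up to $O(\eta)$.
Lemmas~\ref{lem:shift} and~\ref{lem:cancel} hold for arbitrary strategies and
are unaffected. Thus the bound in Lemma~\ref{lem:complete} increases by
$O(N\eta)$, and the bounds on the excess in Lemmas~\ref{lem:exact}
and~\ref{lem:padding} increase by $O(\eta)$. A sufficiently small power of two
$\eta=\Theta(\delta^3)$ makes the total additional error at most $\delta/2$.

Since the losses are rounded, each play of a learner is a rational vector with a
common denominator of $\poly(\log n,1/\delta)$ bits. Every other strategy or
partial strategy is a combination of $\poly(\log n,K,1/\delta)$ such plays and
pure strategies, with explicit rational weights. All numbers therefore have
$\poly(\log n,K,1/\delta)$ bits.

The deterministic algorithm truncates the entries of $A$ to $O(\log(1/\eta))$
bits and computes each product with $O(n^2)$ operations. The randomized
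algorithm estimates $Ax$ by $|x|$ times the average of $O(\eta^{-2}\log(nP))$
truncated columns, drawn independently from $x/|x|$. It estimates $A^\top x$
from rows in the same way, and uses fresh samples for each product. By
Hoeffding's inequality and a union bound, all estimates are accurate to $\eta$
with probability at least $1-1/n$.

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:exact} bounds the regret by $\eps_K+\delta/2$ in exact
arithmetic. The two implementations in Section~\ref{sec:time} add at most
$\delta/2$ and have the stated running times.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sixth}]
The map $J\mapsto J/(1+J)$ is $1$-Lipschitz for $J\ge0$, and
$9K^2+5K-2\le9K(K+1)$. Hence
\[
 \eps_K-\frac16\le J_K-\frac15\le\frac3{20(K+1)}.
\]
Apply Theorem~\ref{thm:main} with $K=\lceil1/\delta\rceil$ and accuracy
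$\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Compute the list of Lemma~\ref{lem:padding}. Run $\textsc{Complete}$ on every
entry with accuracy $5\cdot10^{-6}$, and return the result of least regret. By
Lemma~\ref{lem:complete}, this regret is at most $0.16664+5\cdot10^{-6}$ in
exact arithmetic. All parameters are constants, and the procedure accesses $A$
in the same way as Algorithm~\ref{alg:main}. Section~\ref{sec:time}, with a
sufficiently small constant $\eta$, gives the running times and adds at most
$5\cdot10^{-6}$ to the regret.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sum}]
Given a game $(R,C)$, define a matrix indexed by pure profiles by
$A_{(i,j),(k,l)}\coloneqq(R_{il}+C_{kj})/2$. If $p$ is a distribution over pure
profiles with marginals $x$ and $y$, then
\[
 2\Reg(p)=\Bigl(\max_ie_i^\top Ry-x^\top Ry\Bigr)
          +\Bigl(\max_jx^\top Ce_j-x^\top Cy\Bigr).
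\]
Theorem~\ref{thm:below} gives $p$ with $2\Reg(p)\le0.3333$.
\end{proof}

\section{Conclusion}

Symmetric bimatrix games admit symmetric $1/6$-approximate equilibria that can
be computed in nearly linear time, and in sublinear time with randomization. We
have not determined the optimal polynomial-time constant.
Theorem~\ref{thm:below} shows that it is smaller than $1/6$, and we did not
optimize the margin. It also remains open whether $1/6$ is achievable in general
bimatrix games, since Corollary~\ref{cor:sum} gives this bound only for the
average of the two regrets.

\end{document}
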